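\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{rems}[rem]{Remarks}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ot}{\otimes}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gr}{{\rm Gr}}

\begin{document}

\title{Bideterminant bases and cubic equations for monoids of minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give explicit quadrics and cubics which define the reductive monoid attached to any collection of exterior powers $\La^t$ of the natural $\GL_m$-module. The scheme they define has a bideterminant basis once the primes up to $\max_t\min(t,m-t)$ are inverted, and none of these primes can be spared. For $\La^1$ and $\La^{m-1}$ this is a theorem of Tange. The proof also applies to rectangular matrices. It shows that in characteristic zero the relations between the $t$-minors of a generic matrix are generated in degree at most three, as conjectured by Bruns, Conca and Varbaro. We determine all minimal relations and find that their conjectured list is incomplete for every $t\ge4$. In each positive characteristic we show that minimal relations of arbitrarily high degree occur. We also prove a double centraliser theorem for tensor products of exterior powers.
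\end{abstract}

\maketitle

\section*{Introduction}
Let $k$ be an algebraically closed field and let $\tau=(\tau_1,\ldots,\tau_l)$ be a sequence of integers between $0$ and $m$. The closure of the set of tuples
$$(z_1\La^{\tau_1}g,\ldots,z_l\La^{\tau_l}g),\qquad g\in\GL_m,\quad z_1,\ldots,z_l\in k^\times,$$
is a reductive monoid. Its equations are the multihomogeneous relations between the minors of sizes $\tau_1,\ldots,\tau_l$ of a generic matrix. In this form one can ask for them for $m\times n$ matrices too. Here are three cases in which the answer is known.
\begin{enumerate}[$\bullet$]
\item For maximal minors one has the Pl\"ucker relations.
\item For $m=n$ and $\tau=(1,m-1)$ one obtains the monoid of pairs $(X,Y)$ with $X^TY=XY^T=dI$. Tange \cite[Thm.~3.1]{T} showed that the $\mb Z$-scheme defined by these quadrics has a bideterminant basis, with a straightening law that respects the dominance order. From this he derived the double centraliser theorem for mixed tensor space of Dipper, Doty and Stoll \cite{DDS}.
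\item For $\tau=(2)$ in characteristic zero, Huang, Perlman, Polini, Raicu and Sammartano \cite{HPPRS} showed that quadrics and cubics suffice.
\end{enumerate}
The question of the degrees of the equations for $\tau=(t)$, and for the Rees algebra of the ideal of $t$-minors, was raised by Bruns and Conca \cite{BC}. Bruns, Conca and Varbaro found a list of minimal quadratic and cubic relations in characteristic zero, and conjectured that it is complete \cite[Conj.~2.12]{BCV}. The third result above is the case $t=2$ of their conjecture.

In this paper we extend Tange's theorem to all $\tau$, $m$ and $n$. Put
\begin{equation}\label{eq.e}
e=e(\tau)=\max_a\,\min\big(\tau_a,\ \max(m,n)-\tau_a\big).
\end{equation}
We define a scheme by explicit quadrics and cubics and show that it has a bideterminant basis over every ring in which $e!$ is invertible. In Tange's case $e\le1$, so nothing is inverted, and the cubics are redundant. In characteristic zero we obtain the degree bound conjectured in \cite{BCV} and the complete list of minimal relations. The list in \cite{BCV} turns out to be right for $t\le3$ and too short for every $t\ge4$.

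For square matrices our hypothesis on $e!$ is necessary. Without it there is no bound on the degrees of the equations at all. For $m\ne n$ we have not determined the exact range of primes: the $p$ with $\min(t,m-t,n-t)<p\le e$ are non-exceptional in the sense of \cite{BC}, but are not covered here.

As in \cite{Oe} and \cite{T}, the equations say that a tensor product of generic matrices commutes with certain operators. Ours come from skew Howe duality \cite{H}. A tensor product of $r$ exterior powers is a weight space for $\mathfrak{gl}_r$, on which the products of root vectors along closed cycles act. The main new step is that a map which commutes with the cycles of lengths two and three commutes with all cycles.

Section~\ref{s.prelim} collects known facts about bideterminants and exterior algebras in the form we need. Section~\ref{s.cycles} contains the result on cycles, and Section~\ref{s.basis} the basis theorem and its application to Rees algebras. The minimal relations in characteristic zero are found in Section~\ref{s.minimal}. Section~\ref{s.small} gives the counterexamples in small characteristic, and Section~\ref{s.dc} the double centraliser theorem.

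\section{Preliminaries}\label{s.prelim}
From now on $R$ is a commutative ring and $k$ is any field. When we work over $k$ it is understood that $R=k$. Put $V=R^m$, $W=R^n$ and $A=R[x_{ij}\,|\,1\le i\le m,\,1\le j\le n]$. We regard $x=(x_{ij})$ as the generic linear map from $W$ to $V$.

The dominance order on partitions of the same number is written $\le$. It is reversed by conjugation $\lambda\mapsto\lambda'$. We put $\omega_t=(1^t)$ and write $\ve_i$ for the $i$th unit vector. Let $S$ and $T$ be tableaux of the same shape, with entries in $\{1,\ldots,m\}$ and $\{1,\ldots,n\}$ respectively. Each column of $S$, together with the corresponding column of $T$, specifies a minor of $x$. The product of these minors is the {\it bideterminant} $(S\,|\,T)$. Its {\it content} is the pair of multisets of entries of $S$ and $T$. It is {\it standard} if in both tableaux the columns increase strictly and the rows weakly. The span of the bideterminants of shapes $\le\lambda$ is denoted by $A_{\le\lambda}$.

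\begin{thm}[{\cite[Sect.~1--3]{DEP}}]\label{thm.DEP}\
\begin{enumerate}[{\rm(i)}]
\item Every bideterminant of shape $\lambda$ is an integral linear combination of standard bideterminants of shapes $\le\lambda$ and of the same content.
\item The standard bideterminants are an $R$-basis of $A$.
\end{enumerate}
\end{thm}

In particular $A_{\le\lambda}$ is free, and its formation commutes with base change.

Let $U=R^r$, with basis $y_1,\ldots,y_r$. For $\bu\in\mb Z^r$ put $\La^\bu V=\La^{u_1}V\ot\cdots\ot\La^{u_r}V$. This is the $\bu$-weight space of the $\GL(U)$-module $\La(V\ot U)$. For $i\ne j$ the elementary matrix $1+cE_{ij}$ acts on $\La(V\ot U)$ as $\sum_{a\ge0}c^aE_{ij}^{(a)}$, and $E_{ij}^a=a!\,E_{ij}^{(a)}$. Up to sign, $E_{ij}^{(a)}$ splits off $a$ vectors from the $j$th factor by comultiplication and multiplies them into the $i$th factor. With respect to the monomial basis its transpose is $E_{ji}^{(a)}$.

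A {\it word} is a product of such operators. Its {\it degree} is the sum of the exponents $a$, and its {\it weight} is the sum of the vectors $a(\ve_i-\ve_j)$. We use the same symbol for its actions on $\La(V\ot U)$ and $\La(W\ot U)$. The commutation rules for divided powers \cite[\S26]{Hum} give the following.
\begin{enumerate}
\item[$(*)$] On a given weight space, reordering the factors of a word changes it by an integral linear combination of words of the same weight and smaller degree. The combination is the same for $V$ and $W$.
\end{enumerate}

Let $A_\bu$ be the span of the matrix entries of $\La^\bu x$, that is, of the products of minors of sizes $u_1,\ldots,u_r$. Applying a linear functional $\xi$ to these entries we obtain a linear map $\xi_\bu:\La^\bu W\to\La^\bu V$. Together the $\xi_\bu$ commute with $\GL(U)$ and with all words. For a partition $\bt\in\mb N^r$ let $\Omega(\bt)$ be the set of partitions $\bu\in\mb N^r$ with $\bu\ge\bt$. Then
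\begin{equation}\label{eq.sum}
A_{\le\bt'}=\sum_{\bu\in\Omega(\bt)}A_\bu.
\end{equation}
The next lemma is a dual form of the straightening law.

\begin{lem}\label{lem.dual}
Let $R=k$ and let $\bt\in\mb N^r$ be a partition. Then $\xi\mapsto(\xi_\bu)$ is an isomorphism from $(A_{\le\bt'})^*$ onto the space of families of linear maps $\varphi_\bu:\La^\bu W\to\La^\bu V$, $\bu\in\Omega(\bt)$, such that $h\varphi_\bu=\varphi_\bv h$ for all $\bu,\bv\in\Omega(\bt)$ and all words $h$ of weight $\bv-\bu$.
\end{lem}

\begin{proof}
The map is injective by \eqref{eq.sum}, so it suffices to bound the dimension of the space of families. Fix $\bu$ and take a family with $\varphi_\bv=0$ for all $\bv>\bu$. Suppose that $\bw=\bu+a(\ve_i-\ve_{i+1})\in\mb N^r$ with $a\ge1$. Its decreasing rearrangement $\bv$ satisfies $\bv>\bu$. A signed permutation matrix in $\SL(U)$ gives an isomorphism $\La^\bw\to\La^\bv$. Such a matrix is a product of elementary matrices, so this isomorphism and its inverse are linear combinations of words. Hence
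$$\varphi_\bu E_{i+1,i}^{(a)}=0\quad\text{and}\quad E_{i,i+1}^{(a)}\varphi_\bu=0.$$
By \cite[Thm.~II.2.16]{ABW}, the quotient of $\La^\bu W$ by the images of all $E_{i+1,i}^{(a)}$, $a\ge1$, is the Schur module $L_\bu W$. Its dimension is the number of standard tableaux of shape $\bu'$ with entries at most $n$. By transposition, the common kernel of the $E_{i,i+1}^{(a)}$ in $\La^\bu V$ has dimension $\dim L_\bu V$. So $\varphi_\bu$ lies in a fixed space of dimension $\dim L_\bu V\cdot\dim L_\bu W$. Filtering along a linear refinement of $\le$, we see that the space of families has dimension at most $\sum_\bu\dim L_\bu V\cdot\dim L_\bu W$. By Theorem~\ref{thm.DEP} this is $\dim A_{\le\bt'}$.
\end{proof}

\begin{cor}[cf.\ {\cite[Sect.~3]{Don}}]
Let $k$ be infinite.
\begin{enumerate}[{\rm(i)}]
\item Every $\GL(U)$-homomorphism $\La^d(W\ot U)\to\La^d(V\ot U)$ has the form $\bigoplus_\bu\xi_\bu$ for a functional $\xi$ on $A$.
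\item Every $\GL(V)$-homomorphism $\La^\bu V\to\La^\bv V$ is a linear combination of words.
\end{enumerate}
\end{cor}

\begin{proof}
For (i) let $\bt$ be the smallest partition of $d$ in $\mb N^r$. For $V=W$, (i) says that $\End_{\GL(U)}\La^d(V\ot U)$ is spanned by the image of $\GL(V)$. Interchanging $U$ and $V$ gives (ii), since $\GL(U)$ is generated by diagonal and elementary matrices.
\end{proof}

The remaining two lemmas restate the classical description of products of determinantal ideals, see \cite{DEP} and \cite[Ch.~10]{BV}.

\begin{lem}\label{lem.onto}
Let $m>a\ge b\ge1$ and assume that $\min(b,m-a)!$ is invertible in $R$. Then $E_{12}:\La^aV\ot\La^bV\to\La^{a+1}V\ot\La^{b-1}V$ is surjective, and its transpose $E_{21}$ is injective.
\end{lem}

\begin{proof}
Take $r=2$. The $\SL(U)$-module $\La(V\ot U)=(\La U)^{\ot m}$ is a direct sum of tensor powers of $U$. So our map is a direct sum of maps $\partial:I\mapsto\sum_{j\in I}(I\setminus\{j\})$, from the free module on the $c$-subsets of an $s$-set to that on the $(c-1)$-subsets. Here $c=b-i$ and $s=a+b-2i$, where $i$ is the number of factors $\La^2U$, and $s+i\le m$. Thus $c\le\min(b,m-a)$ and $s\ge2c$.

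Let $K$ be a $(c-1)$-subset and choose a $c$-subset $K'$ disjoint from it. Let $\rho_j$, resp.\ $\sigma_j$, be the sum of the $c$-subsets, resp.\ $(c-1)$-subsets, of $K\cup K'$ which meet $K$ in exactly $j$ elements. Then
$$\partial\rho_j=(j+1)\sigma_j+(c-j)\sigma_{j-1}\qquad(0\le j\le c-1),$$
with $\sigma_{-1}=0$. By induction all $\sigma_j$ lie in the image of $\partial$, and $\sigma_{c-1}=K$.
\end{proof}

If $a\ge m$ or $b=0$, the conclusion holds trivially. We call $\bt\in\mb N^r$ {\it admissible} if all $t_i\le\min(m,n)$ and $e(\bt)!$ is invertible in $R$, where $e(\bt)$ is defined by \eqref{eq.e}.

\begin{lem}\label{lem.path}
Let $\bt$ be an admissible partition. For each $\bu\in\Omega(\bt)$ there is a word $\theta_\bu$ such that, for both $V$ and $W$, the map $\theta_\bu:\La^\bt\to\La^\bu$ is surjective and the transposed word $\theta_\bu^T:\La^\bu\to\La^\bt$ is injective. Moreover $A_\bt=A_{\le\bt'}$.
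\end{lem}

\begin{proof}
Write $\bu-\bt$ as a sum of as few roots $\ve_i-\ve_j$, $i<j$, as possible. Then no index occurs both as an $i$ and as a $j$. Let $\theta_\bu$ be the product of the corresponding $E_{ij}$. Each factor is applied to a weight whose $i$th and $j$th entries $a,b$ satisfy $a\ge t_i\ge t_j\ge b$. Then $\min(b,\max(m,n)-a)\le e(\bt)$, so Lemma~\ref{lem.onto} applies to $V$ and $W$. Finally, $(\La^\bu x)\theta_\bu=\theta_\bu(\La^\bt x)$ and the surjectivity of $\theta_\bu$ give $A_\bu\subseteq A_\bt$. Now use \eqref{eq.sum}.
\end{proof}

\section{Cycles of lengths two and three}\label{s.cycles}
A {\it cycle} of length $s\ge2$ is a word $E_{i_1i_2}E_{i_2i_3}\cdots E_{i_si_1}$ whose {\it vertices} $i_1,\ldots,i_s$ are distinct. On $\La^\bt V$ it affects only the factors $i_1,\ldots,i_s$. It acts on them as $E_{12}E_{23}\cdots E_{s1}$ acts on $\La^{t_{i_1}}V\ot\cdots\ot\La^{t_{i_s}}V$.

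\begin{lem}\label{lem.cycles}
Let $\bt$ be admissible. On $\La^\bt V\oplus\La^\bt W$, every word of weight zero and degree $d$ is a linear combination of products of cycles of total length at most $d$.
\end{lem}

\begin{proof}
We use induction on $d$, so by $(*)$ we may reorder the factors. If $t_i\ge t_j$ and $a>e(\bt)$, then $a>\min(t_j,\max(m,n)-t_i)$. So the weight $\bt+a(\ve_i-\ve_j)$ occurs neither for $V$ nor for $W$. Hence a word with a factor $E_{ij}^{(a)}$ becomes zero when we move that factor to the right end. A word with a factor $E_{ji}^{(a)}$ becomes zero when we move that factor to the left end.

We may therefore assume that all exponents are at most $e(\bt)$. Then the word is a unit times a product of operators $E_{ij}$. View these as the arrows of a directed graph. The weight is zero, so each vertex has as many incoming as outgoing arrows. The set of arrows is thus a disjoint union of cycles.
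\end{proof}

\begin{prop}\label{prop.key}
Let $R=k$ and let $\bt$ be admissible. If a linear map $\varphi:\La^\bt W\to\La^\bt V$ commutes with all cycles of lengths $2$ and $3$, then $\varphi=\xi_\bt$ for some functional $\xi$ on $A_\bt$.
\end{prop}

\begin{proof}
We may assume that $\bt$ is a partition. We first show, by induction on $s\ge4$, that $\varphi$ commutes with every cycle $h=E_{i_1i_2}\cdots E_{i_si_1}$. By Lemma~\ref{lem.cycles} it commutes with all words of weight zero and degree $<s$, so by $(*)$ we may reorder the factors of $h$. Renumber the vertices cyclically so that $t_{i_1}$ is maximal, and put
$$Z=E_{i_1i_2}E_{i_2i_3},\qquad Y=E_{i_3i_4}\cdots E_{i_si_1},\qquad E=E_{i_1i_3},\qquad F=E_{i_3i_1}.$$
We must show that $\varphi$ commutes with $YZ$. It commutes with $FE$, $FZ$ and $YE$, which are cycles of lengths $2$, $3$ and $s-1$.

Put $\bw=\bt+\ve_{i_1}-\ve_{i_3}$. Since $t_{i_1}\ge t_{i_3}$, Lemma~\ref{lem.onto} shows that $E:\La^\bt W\to\La^\bw W$ is surjective and $F:\La^\bw V\to\La^\bt V$ is injective. Given $w\in\La^\bt W$, choose $w'\in\La^\bt W$ with $Zw=Ew'$. Then
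$$FZ\varphi w=\varphi FZw=\varphi FEw'=FE\varphi w'.$$
So $Z\varphi w=E\varphi w'$, and
$$YZ\varphi w=YE\varphi w'=\varphi YEw'=\varphi YZw.$$
This completes the induction. By Lemma~\ref{lem.cycles}, $\varphi$ commutes with all words of weight zero.

Now let $\bu\in\Omega(\bt)$ and take $\theta_\bu$ from Lemma~\ref{lem.path}, with $\theta_\bt=1$. If $\theta_\bu w=0$, then $\theta_\bu^T\theta_\bu\varphi w=\varphi\theta_\bu^T\theta_\bu w=0$, so $\theta_\bu\varphi w=0$. Hence there is a unique $\varphi_\bu:\La^\bu W\to\La^\bu V$ with $\varphi_\bu\theta_\bu=\theta_\bu\varphi$. We also have $\theta_\bu^T\varphi_\bu=\varphi\theta_\bu^T$, as one sees by composing with $\theta_\bu$. For a word $h$ of weight $\bv-\bu$ we get
$$\theta_\bv^T(\varphi_\bv h)\theta_\bu=\varphi\,\theta_\bv^Th\theta_\bu=\theta_\bv^Th\theta_\bu\,\varphi=\theta_\bv^T(h\varphi_\bu)\theta_\bu.$$
So $\varphi_\bv h=h\varphi_\bu$, and Lemma~\ref{lem.dual} provides $\xi$.
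\end{proof}

Often the cycles of length $3$ are not needed.

\begin{lem}\label{lem.two}
Let $r=3$ and let $\mc B_2$ be the algebra of operators on $\La^\bt V\oplus\La^\bt W$ generated by the cycles of length $2$. It contains the cycles of length $3$ in each of the following cases.
\begin{enumerate}[{\rm(i)}]
\item Some $t_i$ is $\le1$ or $\ge\max(m,n)-1$.
\item Some $2(t_i-t_j)$ is invertible in $R$.
\end{enumerate}
\end{lem}

\begin{proof}
By $(*)$, the class of a cycle of length $3$ modulo the submodule $\mc B_2$ does not depend on the order of its factors. So we need only treat one product for each of the two orientations.

(i). Say $i=3$. If $t_3\le1$, then $E_{13}E_{23}$ vanishes on $\La^\bt$, so $(E_{31}E_{13})(E_{32}E_{23})=E_{31}E_{12}E_{23}$. If $t_3\ge\max(m,n)-1$, then $E_{31}E_{32}$ vanishes, so $(E_{13}E_{31})(E_{23}E_{32})=-E_{13}E_{21}E_{32}$. Interchanging $1$ and $2$ gives the other orientation.

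(ii). Say $(i,j)=(1,2)$, and put $\delta=t_1-t_2$. Let $E=E_{12}$, $F=E_{21}$ and
$$C=FE,\qquad Z=E_{13}E_{32},\qquad Y=E_{23}E_{31},\qquad K=E_{13}E_{31}-E_{23}E_{32}.$$
Then $C,K\in\mc B_2$, and $FZ$, $YE$ are cycles of opposite orientations. We have $[E,K]=-2Z$, $[F,K]=2Y$, $[E,Z]=0$ and $[F,Z]=-K$. On the weight space $\bt$ this gives
\begin{equation}\label{eq.comm}
[C,K]=-2(FZ-YE),\qquad [C,FZ]=(\delta+2)FZ-2YE-KC.
\end{equation}
Adding the second identity to its transpose, we obtain
$$[C,FZ-YE]=\delta(FZ+YE)-KC-CK.$$
So $\mc B_2$ contains $FZ-YE$ and $FZ+YE$, and hence $FZ$ and $YE$.
\end{proof}

\section{A bideterminant basis for the monoids of minors}\label{s.basis}
Fix integers $0\le\tau_1,\ldots,\tau_l\le\min(m,n)$, not necessarily distinct, and let $e=e(\tau)$. For $1\le a\le l$ let $X^a$ be the generic linear map $\La^{\tau_a}W\to\La^{\tau_a}V$. Let $P$ be the polynomial ring over $R$ in the entries of these matrices. It is $\mb N^l$-graded, the entries of $X^a$ having degree $\ve_a$. Let $J$ be the ideal defined by the matrix equations
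\begin{align}
E_{12}E_{21}\,(X^a\ot X^b)&=(X^a\ot X^b)\,E_{12}E_{21},\label{eq.quad}\\
E_{12}E_{23}E_{31}\,(X^a\ot X^b\ot X^c)&=(X^a\ot X^b\ot X^c)\,E_{12}E_{23}E_{31},\label{eq.cub}
\end{align}
for all $a,b,c\in\{1,\ldots,l\}$. Let $M$ be the affine $R$-scheme with coordinate ring $R[M]=P/J$. If $m=n$, the solutions are closed under multiplication and $M$ is a monoid scheme.

The matrices $\La^{\tau_a}x$ satisfy the equations, so there is a homomorphism
$$\pi:R[M]\to A[z_1,\ldots,z_l],\qquad X^a\mapsto z_a\La^{\tau_a}x.$$
For $\alpha\in\mb N^l$ put $\lambda(\alpha)=\sum_a\alpha_a\omega_{\tau_a}$.

\begin{thm}\label{thm.main}
Assume that $e!$ is invertible in $R$.
\begin{enumerate}[{\rm(i)}]
\item For every $\alpha\in\mb N^l$, $\pi$ maps $R[M]_\alpha$ isomorphically onto $z^\alpha A_{\le\lambda(\alpha)}$. For $S$ and $T$ of shape $\le\lambda(\alpha)$ we write $(S\,|\,T)_\alpha$ for the preimage of $z^\alpha(S\,|\,T)$.
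\item If $S$ and $T$ have shape $\mu\le\lambda(\alpha)$, then $(S\,|\,T)_\alpha$ is an integral linear combination of standard elements $(S_i\,|\,T_i)_\alpha$ of shapes $\le\mu$ and of the same content.
\item The elements $(S\,|\,T)_\alpha$, with $\alpha\in\mb N^l$ and $S,T$ standard of shape $\le\lambda(\alpha)$, are an $R$-basis of $R[M]$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm.DEP} it is enough to prove (i), and by base change we may take $R=\mb Z[1/e!]$. Write $\alpha=\ve_{a_1}+\cdots+\ve_{a_r}$ in such an order that $\bt=(\tau_{a_1},\ldots,\tau_{a_r})$ is a partition. Then $\bt$ is admissible and $\bt'=\lambda(\alpha)$.

Let $Q$ be the quotient of $(\La^\bt V)^*\ot\La^\bt W$ by the elements $fh\ot w-f\ot hw$, where $h$ is a cycle of length $2$ or $3$. Over $R[M]$ the matrix $X^{a_1}\ot\cdots\ot X^{a_r}$ commutes with these cycles, by \eqref{eq.quad} and \eqref{eq.cub}. So taking its matrix coefficients gives the first of the maps
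$$Q\longrightarrow R[M]_\alpha\stackrel{\pi}{\longrightarrow}z^\alpha A_{\le\bt'}.$$
The first map is clearly surjective, and the second is surjective by Lemma~\ref{lem.path}.

Let $k$ be a residue field of $R$. The dual of $k\ot Q$ is the space of maps $\varphi$ in Proposition~\ref{prop.key}. That proposition therefore says that the composite becomes injective after tensoring with $k$. Since $A_{\le\bt'}$ is free, the kernel of the composite is a direct summand of $Q$. It is finitely generated and vanishes over every residue field, so it is zero. Hence both maps are isomorphisms.
\end{proof}

Let $I_t\subseteq A$ be the ideal generated by the $t$-minors. A multi-Rees algebra is of {\it fibre type} if its defining ideal is generated by the relations of the symmetric algebra together with those of the special fibre.

\begin{cor}
Let $k$ have characteristic $0$ or $>e$.
\begin{enumerate}[{\rm(i)}]
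\item The scheme $M$ is reduced and irreducible. If $k$ is algebraically closed, then \eqref{eq.quad} and \eqref{eq.cub} generate the vanishing ideal of the set of tuples $(z_a\La^{\tau_a}g)_a$, with $g\in\Hom(W,V)$ and $z_a\in k$.
\item For $\tau=(t)$, the ideal of relations between the $t$-minors of a generic $m\times n$ matrix is generated by quadrics and cubics.
\item The multi-Rees algebra $A[I_{\tau_1}z_1,\ldots,I_{\tau_l}z_l]$ is of fibre type. It is defined by \eqref{eq.quad}, \eqref{eq.cub} and the linear syzygies of the ideals $I_{\tau_a}$.
\end{enumerate}
\end{cor}

\begin{proof}
Assertions (i) and (ii) express the injectivity of $\pi$. For (iii) we add an entry $\tau_0=1$ to $\tau$, which does not change $e!$. Setting $z_0=1$ maps the image of $\pi$ onto the multi-Rees algebra. This map is injective, because the exponent of $z_0$ is determined by the other exponents and the degree in $x$. By Lemma~\ref{lem.two}(i), the cubics which involve $X^0=x$ follow from the quadrics. The quadrics with $a=b=0$ are zero, and those with exactly one index $0$ are linear syzygies.
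\end{proof}

For $\tau=(2)$ in characteristic zero, compare \cite{HPPRS}.

\begin{rem}\label{rem.Tange}
We explain how Theorem~\ref{thm.main} contains \cite[Thm.~3.1]{T}. Let $m=n$ and $\tau=(1,m-1)$. Then $e\le1$, so we can take $R=\mb Z$. By Lemma~\ref{lem.two}(i) we can omit \eqref{eq.cub}. Identify $\La^{m-1}V$ with $V^*$, and write $X$ and $Y$ for the matrices of $X^1$ and $X^2$. Up to sign and adding a scalar, $E_{12}E_{21}$ is the flip on $V\ot V$ and $V^*\ot V^*$, and the contraction on $V\ot V^*$ and $V^*\ot V$. So \eqref{eq.quad} says that $X^TY=XY^T=dI$ for some $d$.

We have $\pi(d)=z_1z_2\det x$. By Jacobi's identity, $\pi$ sends an $s$-minor of $Y$ to $\pm z_2^s(\det x)^{s-1}$ times the complementary minor of $x$. Consider a power of $d$ times a rational bideterminant of shape $\lambda$, and let $\alpha$ be the degree of this product. It follows that the product equals $\pm(S\,|\,T)_\alpha$, with $S$ and $T$ of shape $\lambda+\alpha_2\omega_m$. These tableaux are obtained by taking complements of columns and adding full columns, which is Stembridge's bijection \cite{St} between standard rational tableaux and standard tableaux. Thus (ii) and (iii) become the two assertions of Tange's theorem.
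\end{rem}

\section{The minimal relations in characteristic zero}\label{s.minimal}
In this section $k$ has characteristic zero. Let $\nabla(\bu)$ be the irreducible $\GL(U)$-module of highest weight $\bu$. Skew Howe duality \cite{H} states that
\begin{equation}\label{eq.Howe}
\La(V\ot U)=\bigoplus_\bu L_\bu V\ot\nabla(\bu),
\end{equation}
where $\bu$ runs over the partitions in $\mb N^r$. Put $[\bu\,|\,\bv]=(L_\bu V)^*\ot L_\bv W$. This is an irreducible $\GL(V)\times\GL(W)$-module if $u_1\le m$ and $v_1\le n$, and it is zero otherwise. For a partition $\bu\in\mb N^3$ of $3t$ put
$$\bu^*=(2t-u_3,\ 2t-u_2,\ 2t-u_1).$$
Note that $\bu^*=\bu$ if and only if $u_2=t$.

The zero weight spaces in the next lemma were studied by Millson and Toledano Laredo, see \cite[Thm.~4.1]{MTL}. We include a short proof of what we need.

\begin{lem}\label{lem.sl3}
Let $\bt=(t,t,t)$ and let $\bu,\bv\in\mb N^3$ be partitions of $3t$. Under the cycles of length $2$, the weight space $\nabla(\bu)_\bt$ is nonzero and absolutely irreducible. It is isomorphic to $\nabla(\bv)_\bt$ if and only if $\bv\in\{\bu,\bu^*\}$.
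\end{lem}

\begin{proof}
We use the operators from the proof of Lemma~\ref{lem.two}(ii). Put $a=u_1-t$ and $b=t-u_3$, so that $u_2-t=b-a$. By the branching rule, the $\GL_2$-module of highest weight $(t+j,t-j)$ occurs in $\nabla(\bu)$ exactly when
\begin{equation}\label{eq.range}
|a-b|\le j\le\min(a,b),
\end{equation}
and then it occurs once. This range is nonempty, because $u_1\ge u_2\ge u_3$. So $C$ is diagonalisable on $\nabla(\bu)_\bt$, with simple eigenvalues $c_j=j(j+1)$.

Let $\mc D$ be the algebra generated on $\nabla(\bu)_\bt$ by the cycles of length $2$. It contains the projections $q_j$ onto the eigenlines of $C$. By \eqref{eq.comm} with $\delta=0$, it contains $[C,FZ]$. For $i\ne j$ we have $q_iFZq_j=(c_i-c_j)^{-1}q_i[C,FZ]q_j$, while $q_jFZq_j$ is a multiple of $q_j$. Hence $FZ\in\mc D$, and then $YE\in\mc D$. As in Lemma~\ref{lem.cycles}, $\mc D$ now contains all words of weight zero. Since $\nabla(\bu)$ is absolutely irreducible, these span $\End(\nabla(\bu)_\bt)$.

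By \eqref{eq.range}, the spectrum of $C$ determines the unordered pair $\{a,b\}$, and hence $\{\bu,\bu^*\}$. Conversely, twisting by the automorphism $E_{ij}\mapsto-E_{ji}$ of $\mathfrak{sl}_3$ turns $\nabla(\bu)$ into $\nabla(\bu^*)$. This automorphism sends $E_{ij}E_{ji}$ to $E_{ji}E_{ij}$, and these two operators agree on the weight space $\bt$.
\end{proof}

Let $\mathfrak m$ be the ideal of $P$ generated by the variables.

\begin{thm}\label{thm.minimal}
The module $J/\mathfrak mJ$ of minimal relations is the direct sum of the following modules, each taken once.
\begin{enumerate}[{\rm(i)}]
\item In degree $\ve_a+\ve_b$, $a\le b$: the $[\bu\,|\,\bv]$, where $\bu,\bv\in\mb N^2$ are distinct partitions of $\tau_a+\tau_b$ with $u_2,v_2\le\min(\tau_a,\tau_b)$, and with $u_2\equiv v_2\pmod2$ if $a=b$.
\item In degree $3\ve_a$, with $t=\tau_a$: the $[\bu\,|\,\bu^*]$, where $\bu\in\mb N^3$ is a partition of $3t$ with $u_1\le2t$ and $u_2\ne t$.
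\end{enumerate}
\end{thm}

\begin{proof}
Only total degrees $2$ and $3$ occur. Assertion (i) is proved as in \cite{BCV}. By Pieri's rule, $\La^{\tau_a}V\ot\La^{\tau_b}V$ is the multiplicity-free sum of the $L_\bu V$ with $u_2\le\min(\tau_a,\tau_b)$. If $\tau_a=\tau_b=t$, then the flip acts on $L_{(t+j,t-j)}V$ by $(-1)^j$. This gives the decomposition of $P_{\ve_a+\ve_b}$. By Theorem~\ref{thm.main}, the summands which survive in $k[M]$ are those with $\bu=\bv$.

Now let $\alpha=\ve_a+\ve_b+\ve_c$ and $\bt=(\tau_a,\tau_b,\tau_c)$. The functionals on $P_\alpha$ are the maps $\varphi:\La^\bt W\to\La^\bt V$ which commute with the flips of factors that belong to equal indices among $a,b,c$. Such a functional kills $(\mathfrak mJ)_\alpha$ if and only if it commutes with the cycles of length $2$. The flips are polynomials in these cycles, since $E_{12}E_{21}$ acts on $L_{(t+j,t-j)}$ by $j(j+1)$. So by \eqref{eq.Howe}
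\begin{align*}
\big((P/\mathfrak mJ)_\alpha\big)^*&=\Hom_{\mc B_2}(\La^\bt W,\La^\bt V)\\
&=\bigoplus_{\bu,\bv}\ [\bu\,|\,\bv]^*\ot\Hom_{\mc B_2}\big(\nabla(\bv)_\bt,\nabla(\bu)_\bt\big).
\end{align*}
The functionals which kill $J_\alpha$ are those which also commute with the cycles of length $3$. By Proposition~\ref{prop.key} and the corollary to Lemma~\ref{lem.dual}, they are the restrictions of the $\GL(U)$-homomorphisms.

If the entries of $\bt$ are not all equal, Lemma~\ref{lem.two}(ii) gives $(J/\mathfrak mJ)_\alpha=0$. If $\bt=(t,t,t)$, Lemma~\ref{lem.sl3} shows that the displayed sum contains one copy of $[\bu\,|\,\bv]^*$ for each $\bv\in\{\bu,\bu^*\}\cap\mb N^3$, and nothing else. The restrictions of $\GL(U)$-homomorphisms are the terms with $\bv=\bu$. Finally, $\bu^*\in\mb N^3$ means $u_1\le2t$, and $\bu^*\ne\bu$ means $u_2\ne t$.
\end{proof}

Theorem~\ref{thm.minimal}(ii) is stated for distinct $\tau_a$. If $\tau$ has repeated entries, the proof shows that ``degree $3\ve_a$'' must be read as ``each degree $\ve_a+\ve_b+\ve_c$ with $\tau_a=\tau_b=\tau_c=t$''.

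\begin{cor}
Let $m=n$ and let $k$ be any field of characteristic $0$ or $>e$. Then $J$ is generated by quadrics if and only if $e\le1$.
\end{cor}

\begin{proof}
If $e\le1$, use Lemma~\ref{lem.two}(i). Otherwise some $t=\tau_a$ satisfies $2\le t\le m-2$, and $\bu=(t+2,t-1,t-1)$ gives a minimal cubic in characteristic zero. On reduction modulo $p>e$, the dimension of $J_{3\ve_a}$ is unchanged by Theorem~\ref{thm.main}. The dimension of the subspace generated by \eqref{eq.quad} cannot increase.
\end{proof}

\begin{rems}
1.\ Let $\tau=(t)$. The list in \cite[Conj.~2.12]{BCV}, which is restated in \cite[Sect.~1]{BVa}, consists of the quadrics in (i) and those cubics in (ii) for which $\min(u_1-u_2,u_2-u_3)\le1$. For $m,n\ge2t$ these are $2(t-1)$ of the $2\lfloor t^2/4\rfloor$ modules in (ii). So the conjecture holds as stated for $t\le3$ and fails for every $t\ge4$. For example, it misses the relation $[(7,5,0)\,|\,(8,3,1)]$ between the $4$-minors of a $7\times8$ matrix.\\
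2.\ The cubics have a geometric explanation. For $m=n=2t$, the Hodge star operator on $\La^tV$ intertwines $\La^tg$ with $\det(g)\La^t(g^{-1})^T$. Its tensor square therefore preserves each $L_{(t+j,t-j)}V$, so it satisfies all the quadrics. But its tensor cube maps the isotypic component of type $\bu$ onto that of type $\bu^*$.
\end{rems}

\section{Small characteristic}\label{s.small}
In this section $k$ is algebraically closed of characteristic $p>0$, and $m=n$. Put $H=\GL(U)$. Let $\nabla(\nu)$ and $T(\nu)$ be the induced module and the indecomposable tilting module for $H$ of highest weight $\nu$. We use the following facts, for which see \cite{Don} and \cite[II.2, II.E]{Jan}.
\begin{enumerate}[(a)]
\item Every nonzero submodule of $\nabla(\nu)$ contains the weight $\nu$. The module $T(\nu)$ maps onto $\nabla(\nu)$, and all its weights are $\le\nu$. Tensor products of tilting modules are tilting.
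\item If $\nu\in\mb N^r$ is a partition of $d$ with $\nu_1\le m$, then $T(\nu)$ is a direct summand of $\La^{\nu_1'}U\ot\cdots\ot\La^{\nu'_m}U$, and hence of $\La^d(V\ot U)$.
\item Every finite dimensional $H$-module $N$ embeds in a tilting module of the form $N\ot{\rm St}\ot{\rm St}^*$.
\end{enumerate}
To see (c), let ${\rm St}=\nabla((q-1)\rho)$ be a Steinberg module, with $\rho=(r-1,\ldots,1,0)$ and $q$ a power of $p$. Take $q$ so large that $(q-1)\rho\pm\mu$ is dominant for all weights $\mu$ of $N$. By the tensor identity and Kempf's vanishing theorem, $N\ot{\rm St}$ and $N^*\ot{\rm St}$ have good filtrations. Since ${\rm St}$ is self-dual up to a power of $\det$, both $N\ot{\rm St}$ and ${\rm St}^*$ are tilting.

Let $U_i$ be the span of the $y_j$ with $j\ne i$, and put $H_i=\GL(U_i)\times\GL(ky_i)$. A subscript $0$ denotes the zero weight space.

\begin{lem}\label{lem.local}
Let $r\ge3$. There are indecomposable tilting modules $T,T'$ and a linear map $\psi:T_0\to T'_0$ which extends to an $H_i$-homomorphism $T\to T'$ for every $i$, but not to an $H$-homomorphism.
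\end{lem}

\begin{proof}
Let $\Gr_j(U)$ be the Grassmannian of subspaces of codimension $j$. Let $\Sigma_j(U)$ be the space of additive endomorphisms $\sigma$ of its structure sheaf which satisfy $\sigma(f^pg)=f\sigma(g)$. Scalars act by $(c\sigma)(g)=\sigma(cg)$. By duality for the Frobenius morphism \cite[1.3]{BK}, $\Sigma_j(U)$ is the $H$-module of sections of the $(p-1)$th power of the anticanonical bundle. So
$$\Sigma_j(U)\cong\nabla(\nu_j),\qquad\text{where }\nu_j=(p-1)(r\omega_j-j\omega_r).$$
The function $\sigma(1)$ is constant, and $\eta(\sigma)=\sigma(1)^p$ defines an invariant linear functional on $\Sigma_j(U)$. It is nonzero because Grassmannians are Frobenius split \cite[2.2]{BK}. Being invariant, it is nonzero on the zero weight space.

The zero weight space of $\Sigma_1(U)=S^{r(p-1)}U\ot\det^{1-p}$ is a line. Let $v$ be its element with $\eta(v)=1$, and define
$$\psi_0:\Sigma_2(U)_0\to\Sigma_1(U)_0,\qquad\sigma\mapsto\eta(\sigma)v.$$
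We claim that $\psi_0$ extends to an $H_i$-homomorphism. The subspaces which do not contain $y_i$ form an open subset of $\Gr_2(U)$. Projection along $y_i$ is an $H_i$-equivariant retraction $\gamma$ of this subset onto $\Gr_1(U_i)$. For $\sigma\in\Sigma_2(U)$ and a local function $f$ on $\Gr_1(U_i)$, let $\bar\sigma(f)$ be the restriction of $\sigma(f\circ\gamma)$ to $\Gr_1(U_i)$. Then $\sigma\mapsto\bar\sigma$ is an $H_i$-homomorphism $\Sigma_2(U)\to\Sigma_1(U_i)$ which preserves $\eta$. Next, multiplication by $y_i^{p-1}$ is an $H_i$-homomorphism
$$\Sigma_1(U_i)=S^{(r-1)(p-1)}U_i\ot(\det U_i)^{1-p}\longrightarrow\Sigma_1(U)$$
which is bijective on the one-dimensional zero weight spaces. After rescaling it preserves $\eta$. The composite of the two maps extends $\psi_0$.

Choose a surjection $T=T(\nu_2)\to\Sigma_2(U)$ and an embedding of $\Sigma_1(U)$ in a tilting module $T'$. Let $\psi:T_0\to T'_0$ be induced by $\psi_0$. It extends for each $H_i$. Suppose that it extends to an $H$-homomorphism. The image of the extension contains $v$, so by (a) it contains the weight $\nu_1$. The first entry of $\nu_1$ is $(p-1)(r-1)$, whereas every weight of $T$ has first entry at most $(p-1)(r-2)$. This is a contradiction.

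Finally, the component of $\psi$ in some indecomposable summand of $T'$ also fails to extend. We replace $T'$ by that summand.
\end{proof}

\begin{thm}\label{thm.small}\
\begin{enumerate}[{\rm(i)}]
\item If $p\le\min(t,m-t)$, then $A_{(t,t)}\ne A_{\le2\omega_t}$. Hence, for $m=n$, Theorem~\ref{thm.main}{\rm(i)} holds over a ring $R$ if and only if $e!$ is invertible in $R$.
\item Let $r\ge3$. For all sufficiently large $t$ and all $m\ge2t$, the $t$-minors of a generic $m\times m$ matrix over $k$ have a minimal relation of degree $r$.
\end{enumerate}
\end{thm}

\begin{proof}
(i). Take $r=2$. Since $p\le t$ and $t+p\le m$, the $H$-module $N=\La^{2t}(V\ot U)$ has the summand $\det^{t-p}\ot U^{\ot2p}$. The quotient of $S^{2p}U$ by the submodule of $p$th powers is nonzero and does not have the weight $(p,p)$. So $N$ has a simple quotient $L$ with $L_{(t,t)}=0$. Both $N$ and $L$ are self-dual for the duality defined by transposition, so $L$ also embeds in $N$. Thus $N$ has a nonzero endomorphism which vanishes on the weight space $(t,t)$. By Lemma~\ref{lem.dual} it comes from a nonzero functional on $A_{\le2\omega_t}$ which kills $A_{(t,t)}$.

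If $e!$ is not invertible in $R$, then $R$ maps to an algebraically closed field of characteristic $p\le e$. So $\pi$ does not map onto $z_a^2A_{\le2\omega_{\tau_a}}$ for some $a$.

(ii). Take $T$, $T'$ and $\psi$ from Lemma~\ref{lem.local}. The scalars act trivially on $T$ and $T'$, since these are indecomposable and have the weight zero. Let $t$ exceed the absolute values of all entries of their highest weights, and let $m\ge2t$. By (b), $T\ot\det^t$ and $T'\ot\det^t$ are direct summands of $N=\La^{rt}(V\ot U)$. Put $\bt=(t,\ldots,t)\in\mb N^r$. Extending $\psi$ by zero we obtain an endomorphism $\varphi$ of $N_\bt=\La^\bt V$. It extends to an $H_i$-endomorphism of $N$ for each $i$, but not to an $H$-endomorphism.

Let $P$ be the polynomial ring for $\tau=(t)$, and let $I\subseteq P$ be the ideal of all relations between the $t$-minors. View $\varphi$ as an $r$-linear form on $P_1$. Its $H_i$-extension preserves $\La^{(r-1)t}(V\ot U_i)\ot\La^tV$. Fixing the $i$th argument of $\varphi$ amounts to taking a matrix coefficient in the last factor, which leaves a $\GL(U_i)$-endomorphism of the first factor. By the corollary to Lemma~\ref{lem.dual}, the resulting $(r-1)$-linear form factors through the multiplication map $P_1^{\ot(r-1)}\to A$.

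So $\varphi$ is symmetric in any $r-1$ of its arguments. Since $r\ge3$, it is symmetric. As a functional on $P_r$ it kills $P_1I_{r-1}$. If it killed $I_r$, it would have the form $\xi_\bt$ and would extend to an $H$-endomorphism of $N$. Therefore $I_r\ne P_1I_{r-1}$.
\end{proof}

\begin{rem}
For $p=t=2$ and $m=4$, assertion (i) is a known example, see \cite[Ch.~10]{BV}.
\end{rem}

\section{The double centraliser theorem for tensor products of exterior powers}\label{s.dc}
Let $k$ be infinite, let $m=n$ and put $G=\GL(V)$. Let $\bt\in\mb N^r$ be admissible. So the characteristic is $0$ or exceeds $\min(t_i,m-t_i)$ for all $i$. We call an index $i$ {\it small} if $t_i\le m/2$ and {\it large} otherwise.

\begin{lem}\label{lem.lift}
Let $i\ne j$ be both small or both large, with $t_i\ge t_j$. Then every $G$-homomorphism $Z:\La^\bt V\to\La^{\bt+\ve_i-\ve_j}V$ has the form $E_{ij}\beta$ with $\beta\in\End_G(\La^\bt V)$.
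\end{lem}

\begin{proof}
We have $\La^tV\cong\La^{m-t}V^*\ot\det$. Applying this in all factors turns $E_{ij}$ into $\pm E_{ji}$ for $V^*$. So we may assume that $i$ and $j$ are small. For a large index $c$, the factor $\La^{t_c}V$ occurs in both source and target. The isomorphism
$$\Hom_G(N\ot L^*,N'\ot L^*)\cong\Hom_G(N\ot L,N'\ot L)$$
is natural in $N'$, so it allows us to replace $t_c$ by $m-t_c$. We may thus assume that all $t_c!$ are invertible.

By the corollary to Lemma~\ref{lem.dual}, $Z$ is a linear combination of words. So it extends to any vector space $V'\supseteq V$. Take $\dim V'\ge d=\sum_ct_c$. Then $V'^{\ot d}$ is projective among polynomial $\GL(V')$-modules \cite[Ch.~6]{Green}, and so is its summand $\La^\bt V'$. By Lemma~\ref{lem.onto}, $E_{ij}$ is surjective for $V'$. Hence $Z=E_{ij}\beta$ for $V'$. Here $\beta$ is again a linear combination of words, so we can restrict this identity to $V$.
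\end{proof}

\begin{thm}\label{thm.dc}
Let $\mc B\subseteq\End_k(\La^\bt V)$ be the algebra generated by the cycles of lengths $2$ and $3$.
\begin{enumerate}[{\rm(i)}]
\item $\End_{\mc B}(\La^\bt V)$ is spanned by the image of $G$.
\item $\End_G(\La^\bt V)=\mc B$.
\end{enumerate}
\end{thm}

\begin{proof}
(i). This follows from Proposition~\ref{prop.key}, since the evaluations at points of $G$ span $A_\bt^*$.

(ii). By the corollary to Lemma~\ref{lem.dual} and Lemma~\ref{lem.cycles}, $\End_G(\La^\bt V)$ is generated by cycles. Let $h$ be a cycle of length $s\ge4$ and assume that all shorter cycles lie in $\mc B$. By the same two results, $\mc B$ contains all words of weight zero and degree $<s$, and all $G$-endomorphisms which affect fewer than $s$ factors. By $(*)$ we may reorder the factors of $h$.

Suppose that $h$ has two non-adjacent vertices $i,j$ which are both small or both large, say with $t_i\ge t_j$. After a rotation $h=YZ$, where $Z$ has weight $\ve_i-\ve_j$ and each of $Y$ and $Z$ has at most $s-2$ factors. Then $Z$ involves fewer than $s$ tensor factors. Applying Lemma~\ref{lem.lift} to these gives $Z=E_{ij}\beta$ with $\beta\in\mc B$. Since $YE_{ij}$ is a shorter cycle, $h\in\mc B$.

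Among any three vertices of $h$, two are non-adjacent. So the only remaining case is, after renumbering, $h=E_{12}E_{23}E_{34}E_{41}$ with $1,2$ small and $3,4$ large. The algebra $\mc B$ contains
$$[E_{12}E_{24}E_{41},\,E_{23}E_{32}]=E_{13}E_{24}E_{41}E_{32}-E_{23}E_{12}E_{34}E_{41}.$$
The second term is a reordering of $h$. The first is a reordering of $E_{13}E_{32}E_{24}E_{41}$, in which $1$ and $2$ are non-adjacent. So $h\in\mc B$.
\end{proof}

\begin{rem}
If all $t_i\in\{1,m-1\}$, there is no condition on the characteristic. By Lemma~\ref{lem.two}(i) and Remark~\ref{rem.Tange}, $\mc B$ is then generated by flips and contractions, so it is the image of the walled Brauer algebra. In this case Theorem~\ref{thm.dc} is \cite[Thm.~4.1(i)]{T}, first proved in \cite{DDS}.
\end{rem}

\end{document}
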